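\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\def\F{\mathbb{F}}
\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\cC{\mathcal{C}}
\def\cF{\mathcal{F}}
\def\cK{\mathcal{K}}
\def\cT{\mathcal{T}}
\def\cU{\mathcal{U}}
\def\cV{\mathcal{V}}
\def\mfI{\mathfrak{I}}
\def\mfIhat{\widehat{\mathfrak{I}}}
\def\hhat{\widehat{h}}
\def\Hhat{\widehat{H}}
\def\ThZ{\Theta^3_{\Z}}
\def\ThSF{\Theta_{\mathrm{SF}}}
\def\ThAR{\Theta_{\mathrm{AR}}}
\def\id{\mathrm{id}}
\def\one{\mathbf{1}}
\def\co{\colon}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\im}{im}
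\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\GL}{GL}
\def\ev{\mathrm{ev}}
\def\coev{\mathrm{coev}}

\numberwithin{equation}{section}

\title[A rationally trivial summand of the homology cobordism group]{A rationally trivial summand of infinite rank in the homology cobordism group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the three-dimensional homology cobordism group has a $\Z^\infty$-summand whose elements all bound rational homology balls, with a complement containing every Seifert fibered homology sphere. Dai, Hom, Stoffregen, and Truong had found a $\Z^\infty$-summand spanned by Seifert fibered spaces, and Hendricks, Hom, Stoffregen, and Zemke had found a $\Z^\infty$-subgroup of the quotient by such spaces. The proof uses invariant theory in characteristic two to construct new integer-valued homomorphisms on the local equivalence group of involutive Heegaard Floer homology.
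\end{abstract}

\maketitle

\section{Introduction}

The integral homology cobordism group $\ThZ$ is a countable abelian group whose isomorphism type is unknown. Furuta \cite{Furuta} and Fintushel--Stern \cite{FS90} showed that it contains $\Z^\infty$, and Fr{\o}yshov \cite{Froyshov} split off a copy of $\Z$. Dai, Hom, Stoffregen, and Truong \cite{DHST} then proved that $\ThZ$ has a direct summand isomorphic to $\Z^\infty$. Their summand is spanned by the Brieskorn spheres $\Sigma(2i+1,4i+1,4i+3)$. It is detected by a homomorphism $\hhat \co \ThZ \to \mfIhat$ to their \emph{almost local equivalence group}, followed by a family of homomorphisms $\phi_i \co \mfIhat \to \Z$. Rostovtsev \cite{Rostovtsev} later found one more homomorphism from $\mfIhat$ to $\Z$.

Subsequent work has looked beyond the subgroup $\ThSF$ generated by Seifert fibered spaces. Hendricks, Hom, Stoffregen, and Zemke showed that $\ThZ/\ThSF$ is nontrivial \cite{HHSZsurgery}, and then that it has a $\Z^\infty$-subgroup \cite{HHSZquotient}. Mares, Nozaki, and Taniguchi \cite{MNT} recently proved that even graph homology spheres fail to generate $\ThZ$. These results do not produce summands.

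Much less is known about the subgroup
\[
\cK = \ker\left(\ThZ \to \Theta^3_\Q\right)
\]
of classes which bound smooth rational homology balls. Fintushel and Stern \cite{FS84} showed that $\cK$ contains $\Sigma(2,3,7)$, which spans a $\Z$-summand detected by $\phi_1$. Further nonzero elements were given by Akbulut--Larson \cite{AL}, \c{S}avk \cite{SavkMore}, and Simone \cite{Simone}; see also the survey \cite{SavkSurvey}. The analogous subgroup of the knot concordance group contains $\Z^\infty$, by work of Hom, Kang, Park, and Stoffregen \cite{HKPS}. To our knowledge, however, it has remained open whether the rank of $\cK$ exceeds one. The difficulty is that many invariants, including the $d$-invariant, vanish on $\cK$.

We strengthen the main theorem of \cite{DHST} in both of these directions. Let $4_1$ be the figure-eight knot. For odd $n \geq 3$, set
\[
J_n = -2T_{2n,2n+1} \,\#\, T_{2n,4n+1} \qquad \text{and} \qquad Y_n = S^3_{+1}(J_n) \,\#\, {-S^3_{+1}(J_n \# 4_1)}.
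\]

\begin{theorem}\label{thm:main}
Each $Y_n$ bounds a smooth rational homology ball, and the $Y_n$ form a basis of a direct summand of $\ThZ$ isomorphic to $\Z^\infty$. This summand lies in the kernel of $\hhat$ and has a complement containing $\ThSF$.
\end{theorem}

\begin{corollary}\label{cor:main}
Each of the groups $\cK$, $\ThZ/\ThSF$, and $\ker \hhat$ has a direct summand isomorphic to $\Z^\infty$. In particular, the kernel of $\ThZ \to \Theta^3_\Q$ is not finitely generated.
\end{corollary}

We use the involutive Heegaard Floer homology of Hendricks and Manolescu \cite{HM}, through the homomorphism $h \co \ThZ \to \mfI$ to the local equivalence group of Hendricks, Manolescu, and Zemke \cite{HMZ}. The topological input is short. The knots $J_n$ were introduced in \cite{HHSZsurgery, HHSZquotient}, and the calculation there shows that $h(S^3_{+1}(J_n))$ is represented by the three-generator complex
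\[
Z_n \co \qquad \partial y = U^n z, \qquad \iota x = x + U^{n-1} z.
\]
We observe that adding a figure-eight summand to $J_n$ makes this class trivial. Since $4_1$ is rationally slice, doing so does not change the rational homology cobordism class of the surgery.

Most of the work lies in finding homomorphisms which detect $Z_n$. The group $\mfIhat$ only remembers $\iota$ modulo $U$, so $Z_n$ is trivial there. The $\phi_i$ are defined through a classification of the elements of $\mfIhat$, as are the recent homomorphisms of Lipshitz \cite{Lipshitz} in the Khovanov setting. No such classification is available for $\mfI$.

We replace the classification by a general existence statement, Theorem~\ref{thm:numerical}. It applies to a symmetric monoidal functor from a rigid category to graded vector spaces in characteristic two. The theorem says that the functor can be replaced by one which kills all negligible morphisms, without increasing any graded dimension. We begin with the functor $(C, \iota) \mapsto H_*(C/U)$ and apply the theorem repeatedly, at each stage remembering $\partial$ and $\iota$ modulo higher powers of $U$. In the end, every $\iota$-complex is sent to a graded line, and the degree of this line is a homomorphism. Different orders of truncation give a sequence of homomorphisms $P_n \co \mfI \to \Z$, the first of which is the pivotal homomorphism of \cite{DHST}. We set $\psi_n = P_{n-1} - P_n$.

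\begin{proof}[Proof of Theorem~\ref{thm:main} and Corollary~\ref{cor:main}]
By Theorem~\ref{thm:Yn}, the manifold $Y_n$ bounds a rational homology ball and $h(Y_n) = Z_n$. In particular, $\hhat(Y_n) = 0$ by Example~\ref{ex:Zn}. By Theorem~\ref{thm:psi}, the maps $\psi_n \circ h$ assemble into a homomorphism
\[
\vec{\psi} \co \ThZ \longrightarrow \bigoplus_{n \geq 3 \text{ odd}} \Z
\]
which vanishes on $\ThSF$ and sends the $Y_n$ to the standard basis. Hence
\[
\ThZ = \operatorname{span}\{Y_n\} \oplus \ker \vec{\psi}.
\]
Moreover, $\vec{\psi}$ induces a surjection from each group in Corollary~\ref{cor:main} onto $\Z^\infty$, and such a surjection splits.
\end{proof}

\begin{remark}
The same proof allows $\ThSF$ to be replaced by the subgroup $\ThAR$ generated by almost-rational plumbed homology spheres. Our method also shows that the subgroup constructed in \cite{HHSZquotient} is itself a summand; see Theorem~\ref{thm:HHSZ}.
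\end{remark}

\subsection*{Organization}
Section~\ref{sec:2} recalls the group $\mfI$ and the complexes we need. Section~\ref{sec:3} introduces truncated complexes and negligible morphisms. Section~\ref{sec:4} contains the invariant theory, from which we deduce Theorem~\ref{thm:numerical} in Section~\ref{sec:5}. These two sections involve no Floer theory. We construct the $P_n$ in Section~\ref{sec:6}. In Section~\ref{sec:7}, we compute $h(Y_n)$ and give a second application.

\section{Involutive Floer Complexes}\label{sec:2}

Throughout, $\F = \Z/2\Z$ and $U$ has degree $-2$. All complexes are free, finitely generated, and $\Z$-graded, with differential of degree $-1$. Bases are homogeneous, and chain maps preserve the grading.

\subsection{The local equivalence group}

\begin{definition}[{\cite[Section 8]{HMZ}}]
An \emph{$\iota$-complex} is a pair $(C, \iota)$, where $C$ is a complex over $\F[U]$ with $U^{-1}H_*(C) \cong \F[U,U^{-1}]$ supported in even degrees, and $\iota \co C \to C$ is a chain map with $\iota^2 \simeq \id$. We put $\omega = 1 + \iota$. A \emph{local map} is a chain map which commutes with $\iota$ up to homotopy and induces an isomorphism on $U^{-1}H_*$. Two $\iota$-complexes are \emph{locally equivalent} if there are local maps between them in both directions.
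\end{definition}

The local equivalence classes form an abelian group $\mfI$ under tensor product. Sending $Y$ to $(\mathit{CF}^-(Y), \iota)$, graded so that the generator for $S^3$ has degree zero, defines a homomorphism $h \co \ThZ \to \mfI$ \cite[Theorem 1.8]{HMZ}.

The group $\mfIhat$ of \cite{DHST} is obtained by imposing each condition on $\iota$ only modulo $U$, and by shifting gradings so that the top nontorsion class of $H_*(C)$ has degree zero. Its elements are represented by \emph{almost $\iota$-complexes}. The map $\hhat$ is $h$ followed by the forgetful map $\mfI \to \mfIhat$.

\subsection{Two families of examples}
Both families have generators $x$, $y$, and $z$. We list only the nonzero values of $\partial$ and $\omega$.

\begin{example}\label{ex:Xi}
For $i \geq 1$, let $X_i$ be given by
\[
\partial y = U^i z, \qquad \omega x = z, \qquad \gr(x) = \gr(z) = 0, \quad \gr(y) = 1-2i.
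\]
Up to a grading shift, this is the class of $\Sigma(2i+1,4i+1,4i+3)$, and $\phi_j(X_i) = \delta_{ij}$ \cite{DHST}. Dai and Stoffregen \cite[Theorem 1.1]{DS} proved that every element of $h(\ThAR)$ is, up to a grading shift, an integer combination of the $X_i$. Recall that $\ThSF \subset \ThAR$.
\end{example}

\begin{example}\label{ex:Zn}
For $n \geq 1$, let $Z_n$ be given by
\[
\partial y = U^n z, \qquad \omega x = U^{n-1} z, \qquad \gr(x) = 0, \quad \gr(y) = -1, \quad \gr(z) = 2n-2.
\]
If $n \geq 2$, then $\omega \equiv 0 \bmod U$. Inclusion of and projection onto the span of $x$ then show that $Z_n$ is trivial in $\mfIhat$.
\end{example}

\section{Truncated Complexes}\label{sec:3}

\subsection{Tensor categories and fiber functors}
In this paper, a \emph{tensor category} is an essentially small, additive, $\F$-linear, rigid symmetric monoidal category with finite morphism sets and $\End(\one) = \F$. It need not be abelian. Each endomorphism $f$ has a trace $\tr(f) \in \F$. The following notion is standard.

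\begin{definition}
A morphism $f \co X \to X'$ is \emph{negligible} if $\tr(gf) = 0$ for all $g \co X' \to X$. An object is negligible if its identity morphism is.
\end{definition}

\begin{definition}
A \emph{graded fiber functor} on a tensor category $\cC$ is an additive symmetric monoidal functor $F$ from $\cC$ to the category of finite-dimensional $\Z$-graded vector spaces and degree-zero maps, over some field of characteristic two. We do not require $F$ to be faithful. We call $F$ \emph{numerical} if it sends every negligible morphism to zero. We write $F' \leq F$ if
\[
\dim F'(X)_d \leq \dim F(X)_d \qquad \text{for all objects } X \text{ and all } d \in \Z.
\]
Here $F$ and $F'$ may be defined over different fields.
\end{definition}

Monoidal functors are always understood to be strong. They therefore preserve duals, traces, and partial traces.

\subsection{The categories $\cC_{i,j}$}
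We will remember $\partial$ modulo $U^j$ and $\iota$ modulo $U^i$. Set $U^\infty = 0$.

\begin{definition}
Let $1 \leq j \leq \infty$, and let $i$ be an integer with $0 \leq i \leq j$. An object of $\cC_{i,j}$ is a complex $C$ over $\F[U]/U^j$, together with a homotopy class of chain maps $\iota \co C/U^i \to C/U^i$ satisfying $\iota^2 \simeq \id$. A morphism is a homotopy class of chain maps whose reduction modulo $U^i$ commutes with $\iota$ up to homotopy. When $i = 0$, there is no involution.
\end{definition}

We give $\cC_{i,j}$ the product $(C \otimes C', \iota \otimes \iota')$. The dual of $(C, \iota)$ is $(C^\vee, \iota^\vee)$. The usual evaluation and coevaluation maps commute with the involutions up to homotopy, because $\iota^2 \simeq \id$. Thus $\cC_{i,j}$ is a tensor category. The trace of a morphism is the matrix trace of any chain map representing it; the diagonal entries have degree zero and so lie in $\F$.

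For $i \leq i'$ and $j \leq j'$, reduction gives a symmetric monoidal functor $\cC_{i',j'} \to \cC_{i,j}$. We use it without comment to regard a graded fiber functor on $\cC_{i,j}$ as one on $\cC_{i',j'}$, where it need no longer be numerical. By the K\"unneth theorem,
\[
\Hhat(C, \iota) = H_*(C/U)
\]
is a graded fiber functor on every $\cC_{i,j}$. Note that $\iota$-complexes and local maps give objects and morphisms of every $\cC_{i,j}$. Almost $\iota$-complexes and their local maps give objects and morphisms of $\cC_{1,\infty}$.

\begin{lemma}\label{lem:negligible}
Let $(C, \iota)$ be an object of $\cC_{i,j}$.
\begin{enumerate}
\item Suppose $C$ has a basis $\{y_l, z_l\}$ with $\partial y_l = U^{\eta_l} z_l$ and $\partial z_l = 0$, where $0 \leq \eta_l < j$. Then every chain map $C \to C$ has trace zero. In particular, $(C, \iota)$ is negligible.
\item Suppose $\partial \equiv 0 \bmod U^i$, and $C$ has a basis $\{y_l, z_l\}$ with $\omega y_l = U^{\eta_l} z_l$ and $\omega z_l = 0$, where $0 \leq \eta_l < i$. Then $(C, \iota)$ is negligible.
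\end{enumerate}
\end{lemma}

\begin{proof}
Let $f$ be a chain map, with diagonal entries $\alpha_l$ at $y_l$ and $\beta_l$ at $z_l$. In case (1), comparing coefficients of $z_l$ in $\partial f y_l = f \partial y_l$ gives $\alpha_l U^{\eta_l} = \beta_l U^{\eta_l}$. Since $\eta_l < j$, we have $\alpha_l = \beta_l$, and so $\tr(f) = 0$.

In case (2), the complex $C/U^i$ has zero differential. An endomorphism of $(C, \iota)$ therefore commutes with $\omega$ exactly on $C/U^i$. The same comparison now applies with $\omega$ in place of $\partial$.
\end{proof}

\section{Tensor Systems}\label{sec:4}

In this section, $k$ is an algebraically closed field of characteristic two, and $V$ is a finite-dimensional vector space over $k$. We write $G = \GL(V)$. A \emph{tensor} on $V$ is a linear map $V^{\otimes a} \to V^{\otimes b}$ with $a, b \geq 0$.

\subsection{Specializations}
Fix a finite list of pairs $(a_1, b_1), \ldots, (a_s, b_s)$, and let
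\[
W = W(V) = \bigoplus_{i=1}^s \Hom(V^{\otimes a_i}, V^{\otimes b_i}).
\]

\begin{definition}
A \emph{tensor system} is a pair $(V, w)$, where $V$ is $\Z$-graded and $w = (w_1, \ldots, w_s) \in W$ consists of degree-zero tensors.

A \emph{term} is a formal expression built from symbols for the $w_i$ and from permutations of tensor factors (including identity maps), using $k$-linear combinations, compositions, tensor products, and partial traces. A term $\tau$ has a value $\tau(w)$, which is a degree-zero tensor. We say that the tensors $\tau(w)$ are \emph{generated by} $w$. We use the same phrase for any finite collection of tensors.
\end{definition}

For each term, the map $w \mapsto \tau(w)$ is polynomial and $G$-equivariant. Write $\rk_d \tau(w)$ for the rank of $\tau(w)$ in degree $d$.

\begin{definition}
A tensor system $(V', w')$ is a \emph{specialization} of $(V, w)$ if
\[
\rk_d \tau(w') \leq \rk_d \tau(w) \qquad \text{for every term } \tau \text{ and every } d \in \Z.
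\]
\end{definition}

This relation is reflexive and transitive, and it implies $\dim V' \leq \dim V$. Any equation between terms which holds for $w$ also holds for $w'$.

Our first lemma simplifies a tensor system by degenerating it and by taking homology. The latter operation is a characteristic two analogue of the functor of Duflo and Serganova \cite{DufloSerganova}.

\begin{lemma}\label{lem:reduction}
Every tensor system has a specialization $(V, w)$ such that:
\begin{enumerate}
\item the orbit $Gw$ is closed in $W$; and
\item if $H \subset G$ is the scheme-theoretic stabilizer of $w$, then $H^\circ$ is diagonalizable and $H/H^\circ$ has odd order.
\end{enumerate}
\end{lemma}

\begin{proof}
Among all specializations, choose $(V, w)$ with $\dim V$ minimal, and subject to this with $\dim Gw$ minimal. We may assume $V \neq 0$. Let $\gamma \co \mathbb{G}_m \to G$ be the cocharacter defining the grading. It fixes $w$, and so it factors through $H^\circ$.

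Suppose $Gw$ is not closed. By Kempf's theorem \cite[Theorem 3.4 and Corollary 3.5]{Kempf}, there is a parabolic subgroup containing $H(k)$ with the following property: each of its maximal tori has a cocharacter $\lambda$ for which $w' = \lim_{t \to 0} \lambda(t) w$ exists and lies outside $Gw$. Choose a maximal torus containing the image of $\gamma$. Then $\lambda(t)$ preserves the grading, so $(V, w')$ is a tensor system. Since $\tau(w') = \lim_{t \to 0} \lambda(t) \tau(w)$ and rank cannot increase in a limit, it is a specialization. Its orbit has smaller dimension, a contradiction. This proves (1).

For (2), note that every finite-dimensional $H$-module is graded by $\gamma$. Suppose that $D$ is a $k$-linear symmetric monoidal functor from such modules to graded vector spaces, and that $D(L)_d$ is naturally a subquotient of $L_d$. Put $V' = D(V)$ and $w_i' = D(w_i)$. Then $\tau(w') = D(\tau(w))$ for every term, so $(V', w')$ is a specialization. Minimality therefore forces $\dim D(V) = \dim V$. We use this observation twice.

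The Lie algebra $\mathfrak{h} = \{\xi \in \End(V) : \xi \cdot w = 0\}$ is graded and closed under squaring. Suppose it has a nonzero nilpotent element. Then it has a homogeneous one: either $\mathfrak{h}$ is concentrated in degree zero, or it has a nonzero homogeneous element of nonzero degree, which is automatically nilpotent. By repeated squaring, we obtain a homogeneous $\xi \neq 0$ in $\mathfrak{h}$ with $\xi^2 = 0$. This element acts with square zero on every $H$-module, and acts on tensor products by the Leibniz rule. By the K\"unneth theorem,
\[
D(L) = \ker (\xi|_L)/\im (\xi|_L)
\]
is a functor as above, and $\dim D(V) < \dim V$. This is impossible. Thus $\mathfrak{h}$ has no nonzero nilpotent elements, and $H$ has no subgroup isomorphic to $\alpha_2$. A connected affine algebraic group scheme over $k$ with no such subgroup is diagonalizable \cite[IV, \S 3, 3.7]{DG}.

Now suppose $H/H^\circ$ has an element of order two, and lift it to $H(k)$. The unipotent part of the lift is nontrivial and has order a power of two. Hence $H(k)$ contains an element $g$ of order two. Set
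\[
D(L) = \ker\big((1+g)|_L\big)/\im\big((1+g)|_L\big).
\]
Every $k[\Z/2]$-module is a sum of trivial and free modules, and a tensor product with a free module is free. Thus the natural map $D(L) \otimes D(L') \to D(L \otimes L')$ is an isomorphism, and $D$ is symmetric monoidal. To grade it, decompose $L$ into weight spaces $L_\chi$ for $H^\circ$. These are permuted by $g$, and each interchanged pair forms a free module. Therefore
\[
D(L) = \bigoplus_{g\chi = \chi} \ker\big((1+g)|_{L_\chi}\big)/\im\big((1+g)|_{L_\chi}\big).
\]
Each $L_\chi$ lies in a single degree, and we give the corresponding summand that degree. This grading is compatible with tensor products, and $D(L)_d$ is naturally a subquotient of $L_d$. Since $g \neq 1$, we again have $\dim D(V) < \dim V$, which is impossible.
\end{proof}

A group scheme as in Lemma~\ref{lem:reduction}(2) is linearly reductive; that is, all of its representations are semisimple \cite[IV, \S 3, 3.6]{DG}.

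\subsection{Invariants of the stabilizer}
We next show that in the situation of Lemma~\ref{lem:reduction}, every $H$-invariant tensor is generated by $w$. Results of this kind are known in characteristic zero; compare \cite{Schrijver, DerksenMakam}. In our setting, invariants need not lift along surjections of $G$-modules. We overcome this by tensoring with Steinberg modules. The next lemma is a known property of these modules, which underlies the study of abelian envelopes of tilting modules in \cite{CEH}. We include the argument.

\begin{lemma}\label{lem:steinberg}
Let $V \neq 0$. There are nonzero $G$-modules $S_1, S_2, \ldots$, each a direct summand of a tensor power of $V$, with the following property. If $A \to A'$ is a surjection of finite-dimensional rational $G$-modules, then $A \otimes S_r \to A' \otimes S_r$ splits for all sufficiently large $r$.
\end{lemma}

\begin{proof}
Let $N = \dim V$ and $\lambda_r = (2^r - 1)(N-1, \ldots, 1, 0)$. Let $S_r = \ind_B^G \lambda_r$, where $B$ is the negative Borel subgroup. This is the $r$th Steinberg module. It is simple, and $S_r^*$ is a twist of $S_r$ by a power of the determinant \cite[II.3.18--19]{Jantzen}. In particular, $S_r$ is the indecomposable tilting module of highest weight $\lambda_r$. The indecomposable summands of $V^{\otimes q}$ are the indecomposable tilting modules indexed by $2$-regular partitions of $q$ with at most $N$ parts \cite[Section 4]{Erdmann}. The parts of $\lambda_r$ are distinct, so $S_r$ is a summand of a tensor power of $V$.

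Let $L$ be a finite-dimensional $G$-module. For large $r$, the weight $\lambda_r + \mu$ is dominant for every weight $\mu$ of $L$. The tensor identity gives $L \otimes S_r = \ind_B^G(L \otimes \lambda_r)$. Filtering $L$ by one-dimensional $B$-modules and applying Kempf vanishing \cite[II.4.5]{Jantzen}, we see that $L \otimes S_r$ has a good filtration.

Apply this to $A'' = \ker(A \to A')$ and to $(A')^*$. For large $r$, the module $A'' \otimes S_r$ has a good filtration, while $A' \otimes S_r$ has a Weyl filtration. Hence $\Ext^1_G(A' \otimes S_r, A'' \otimes S_r) = 0$ by \cite[II.4.13]{Jantzen}.
\end{proof}

For $\dim V > 1$, the modules $S_r$ have even dimension, so we cannot remove a factor of $S_r$ simply by taking a trace. The following lemma provides a substitute.

\begin{lemma}\label{lem:finiteset}
Let $H \subset G$ be a closed subgroup scheme with $H^\circ$ diagonalizable and $\Gamma = H/H^\circ$ of odd order. There is a finite set $\cF$ of $H$-invariant tensors with the following property. For every $q \geq 0$ and every nonzero $e \in \End_G(V^{\otimes q})$, some $u \in \End(V^{\otimes q})$ generated by $\cF$ satisfies $\tr(eu) \neq 0$.
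\end{lemma}

\begin{proof}
The case $q = 0$ is trivial. Choose a basis $v_1, \ldots, v_N$ of weight vectors for $H^\circ$, with coordinate projections $p_1, \ldots, p_N$. These commute with $H^\circ$, so $p_i^g = g p_i g^{-1}$ is well-defined for $g \in \Gamma$. Let $P$ be the regular representation of $\Gamma$, with basis $\{\epsilon_g\}$. The maps
\[
\mu_i \co P \otimes V \to P \otimes V, \qquad \epsilon_g \otimes v \mapsto \epsilon_g \otimes p_i^g v
\]
commute with $H^\circ$ and with $H(k)$, and hence with $H$.

Since $V$ is a faithful $H$-module, $P$ is a subquotient of a finite direct sum $M$ of modules of the form $V^{\otimes a} \otimes (V^*)^{\otimes b}$ \cite[3.5]{Waterhouse}. By linear reductivity, it is a summand. Extend each $\mu_i$ by zero to an endomorphism of $M \otimes V$. After moving the dual factors between source and target, each block of this endomorphism is an $H$-invariant tensor on $V$. Let $\cF$ consist of all these blocks.

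Given $I = (i_1, \ldots, i_q)$, let $\mu_{i_l}$ act on $M$ and on the $l$th copy of $V$ in $M \otimes V^{\otimes q}$. Composing these $q$ maps and taking the partial trace over $M$ yields
\[
u_I = \sum_{g \in \Gamma} p_{i_1}^g \otimes \cdots \otimes p_{i_q}^g.
\]
Expanding in blocks shows that $u_I$ is generated by $\cF$.

Write $v_I = v_{i_1} \otimes \cdots \otimes v_{i_q}$. The map $e$ is nonzero and commutes with the diagonal torus. Hence there are an $I$ and a permutation $\sigma$ of the tensor factors such that the coefficient $c$ of $v_I$ in $e\sigma v_I$ is nonzero. Since $e\sigma$ commutes with $G$,
\[
\tr(e \sigma u_I) = |\Gamma| \tr\big(e\sigma (p_{i_1} \otimes \cdots \otimes p_{i_q})\big) = |\Gamma| c \neq 0.
\]
We take $u = \sigma u_I$.
\end{proof}

\begin{lemma}\label{lem:full}
Suppose $(V, w)$ satisfies conditions (1) and (2) of Lemma~\ref{lem:reduction}. Then every $H$-invariant tensor is generated by $w$.
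\end{lemma}

\begin{proof}
We may assume $V \neq 0$. Let $e_r \in \End_G(V^{\otimes q_r})$ be an idempotent with image $S_r$. We use the first fundamental theorem of invariant theory, which holds in every characteristic \cite{DP}: the space $\Hom_G(V^{\otimes a}, V^{\otimes b})$ is zero if $a \neq b$, and is spanned by permutations if $a = b$.

Let $f \in E = \Hom(V^{\otimes a}, V^{\otimes b})$ be $H$-invariant. We first claim that $f \otimes e_r$ is generated by $w$ for all large $r$. Since $H$ is the scheme-theoretic stabilizer, the orbit $O = Gw$ is isomorphic to $G/H$. Thus $gw \mapsto gf$ is an equivariant morphism $O \to E$. We view it as an element $c \in (k[O] \otimes E)^G$, whose value at $w$ is $f$. Since $O$ is closed, the tensor algebra of $W^*$ surjects onto $k[O]$. Choose $m$ so large that the image $A' \subset k[O]$ of
\[
A = \bigoplus_{d \leq m} (W^*)^{\otimes d}
\]
satisfies $c \in A' \otimes E$. By Lemma~\ref{lem:steinberg}, for large $r$ the map
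\[
A \otimes E \otimes \End(S_r) \to A' \otimes E \otimes \End(S_r)
\]
is a split surjection of $G$-modules. Hence $c \otimes e_r$ lifts to a $G$-invariant element of $A \otimes E \otimes \End(V^{\otimes q_r})$. Evaluating this lift on the tensor powers of $w$ gives $f \otimes e_r$. By the first fundamental theorem, each component of the lift is a linear combination of pairings between its $V$-factors and its $V^*$-factors. The evaluation is thus a linear combination of tensors obtained from copies of the $w_i$ and of $\id_V$ by contracting and permuting factors. This proves the claim.

Let $\cF$ be as in Lemma~\ref{lem:finiteset}. Choose a single $r$ for which the claim holds for every member of the finite set $\cF \cup \{f\}$, and write $e = e_r$. Let $\cT$ be the set of tensors $t$ such that $t \otimes e$ is generated by $w$. It contains the permutations, since $e$ is a linear combination of permutations. It is closed under linear combinations, partial traces, and tensoring with identity maps. It is closed under composition, because
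\[
(t \otimes e)(t' \otimes e) = tt' \otimes e.
\]
It is therefore also closed under tensor products. Hence $\cT$ contains every tensor generated by $\cF \cup \{f\}$.

Now choose $u$ generated by $\cF$ with $\tr(eu) \neq 0$. Then $f \otimes u \in \cT$, so $f \otimes u \otimes e$ is generated by $w$. Contracting $u$ against $e$ shows that $\tr(eu) f$ is generated by $w$, and hence so is $f$.
\end{proof}

\begin{theorem}\label{thm:systems}
Every tensor system $(V, w)$ has a specialization $(V', w')$ with the following property. If $\tau$ is a term such that $\tr(\sigma(w) \tau(w)) = 0$ for every term $\sigma$ for which this trace is defined, then $\tau(w') = 0$.
\end{theorem}

\begin{proof}
Take $(V', w')$ as in Lemma~\ref{lem:reduction}, with stabilizer $H$. Suppose $\tau(w') \neq 0$. This tensor is $H$-invariant, so by linear reductivity some $H$-invariant linear functional is nonzero on it. In other words, there is an $H$-invariant tensor $f$ with $\tr(f \tau(w')) \neq 0$. By Lemma~\ref{lem:full}, $f = \sigma(w')$ for some term $\sigma$. The term $\tr(\sigma\tau)$ is nonzero on $w'$, and hence is nonzero on $w$.
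\end{proof}

\section{Existence of Numerical Fiber Functors}\label{sec:5}

We now pass from finitely many tensors to an entire category.

\begin{theorem}\label{thm:numerical}
Let $F$ be a graded fiber functor on a tensor category $\cC$. Then there is a numerical graded fiber functor $F'$ on $\cC$ with $F' \leq F$.
\end{theorem}

\begin{proof}
We may assume that $\cC$ is small and that $F$ is defined over an algebraically closed field $k$. Let $\Sigma$ be a finite set of objects containing $\one$. Put $M = \bigoplus_{X \in \Sigma} X$ and $V = F(M)$. There are finitely many morphisms $f \co M^{\otimes a} \to M^{\otimes b}$ with $0 \leq a, b \leq 2$, and the maps $F(f)$ form a tensor system $(V, w)$. Let $(V', w')$ be the specialization given by Theorem~\ref{thm:systems}. Write $f'$ for the component of $w'$ indexed by $f$.

For $X \in \Sigma$, let $e_X \in \End(M)$ be the projection onto $X$. Then $e_X'$ is idempotent, and we define $F_\Sigma(X) = \im e_X'$. By the definition of a specialization,
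\begin{equation}\label{eq:bound}
\dim F_\Sigma(X)_d \leq \dim F(X)_d \qquad \text{for all } d.
\end{equation}
A morphism $f \co X \to Y$ between members of $\Sigma$ can be viewed as an endomorphism of $M$ satisfying $f = e_Y f e_X$. Thus $f'$ induces a map $F_\Sigma(f) \co F_\Sigma(X) \to F_\Sigma(Y)$. If $X$, $Y$, and $X \otimes Y$ all lie in $\Sigma$, then the evident morphisms $M \otimes M \to X \otimes Y \to M$ and $M \to X \otimes Y \to M \otimes M$ induce inverse isomorphisms
\[
F_\Sigma(X) \otimes F_\Sigma(Y) \cong F_\Sigma(X \otimes Y).
\]
Likewise, the inclusion and projection of $\one$ give $k \cong F_\Sigma(\one)$. Consider any instance of the axioms of an additive symmetric monoidal functor in which all the objects involved belong to $\Sigma$. It is an equation between terms which holds for $w$. It therefore holds for $w'$, and so for $F_\Sigma$.

Suppose that $f \co X \to Y$ is negligible, with $X, Y \in \Sigma$. Then it is negligible as an endomorphism of $M$. Since $F$ preserves partial traces, the value on $w$ of any term is a $k$-linear combination of images under $F$ of morphisms of $\cC$. Hence $\tr(\sigma(w) F(f)) = 0$ for every term $\sigma$ with value in $\End(V)$. Theorem~\ref{thm:systems} gives $F_\Sigma(f) = 0$.

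Finally, choose an ultrafilter on the set of all $\Sigma$ which contains $\{\Sigma : \Sigma \supset \Sigma_0\}$ for each $\Sigma_0$. Let $k'$ be the corresponding ultrapower of $k$. For a fixed $X$, the space $F_\Sigma(X)$ is defined for almost all $\Sigma$. Let $F'(X)$ be the ultraproduct of these spaces, and define $F'$ on morphisms in the same way. By \eqref{eq:bound}, $F'(X)$ is a finite-dimensional graded $k'$-vector space with $\dim F'(X)_d \leq \dim F(X)_d$. Ultraproducts of spaces of bounded dimension commute with tensor products. Each instance of the axioms, and each equation $F_\Sigma(f) = 0$ with $f$ negligible, holds for almost all $\Sigma$. Thus $F'$ is a numerical graded fiber functor.
\end{proof}

\begin{remark}
For the quotient of a representation category by its negligible morphisms, the existence of an \emph{ungraded} fiber functor in characteristic two is a consequence of a theorem of Coulembier, Etingof, and Ostrik \cite{CEO}. We do not use their theorem. What we need from Theorem~\ref{thm:numerical} is the grading, which makes our homomorphisms integer-valued, and the inequality in each degree, which allows us to compute them.
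\end{remark}

\section{Homomorphisms from $\mfI$ to $\Z$}\label{sec:6}

\subsection{Degrees of lines}
We say that an object $X = (C, \iota)$ of $\cC_{i,\infty}$ has \emph{one tower} if $U^{-1}H_*(C)$ has rank one over $\F[U,U^{-1}]$. Such a complex has a basis $\{x, y_l, z_l\}$ in which the only nonzero differentials are $\partial y_l = U^{\eta_l} z_l$. In particular, its rank is odd.

\begin{lemma}\label{lem:line}
Let $X = (C, \iota)$ be an object of $\cC_{i,\infty}$ with one tower, and suppose that $U^m$ annihilates the torsion of $H_*(C)$. If $F$ is a numerical graded fiber functor on $\cC_{i,j}$ with $m < j \leq \infty$, then $F(X)$ is one-dimensional.
\end{lemma}

\begin{proof}
Consider $\coev \co \one \to X \otimes X^\vee$ and $\ev \co X \otimes X^\vee \to \one$. Since $C$ has odd rank, $\ev \circ \coev = 1$. Thus $p = \id + \coev \circ \ev$ is the projection onto the direct summand $N = \ker \ev$ of the complex $C \otimes C^\vee$. By the K\"unneth theorem, $H_*(N)$ is annihilated by $U^m$. Hence $N/U^j$ has a basis as in Lemma~\ref{lem:negligible}(1).

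For any endomorphism $g$ of $X \otimes X^\vee$ in $\cC_{i,j}$, the trace of $gp$ is the trace of the chain map $pgp$ on $N/U^j$, which is zero. So $p$ is negligible and $F(p) = 0$. It follows that $F(\ev)$ identifies $F(X) \otimes F(X^\vee)$ with the ground field.
\end{proof}

Let $L$ be a numerical graded fiber functor on $\cC_{i,\infty}$. If $X$ has one tower, we may now define $\deg L(X) \in \Z$ to be the degree in which the line $L(X)$ is supported.

\begin{lemma}\label{lem:hom}
The map $X \mapsto \deg L(X)$ induces a homomorphism $\mfI \to \Z$. If $i = 1$, it also induces a homomorphism $\mfIhat \to \Z$.
\end{lemma}

\begin{proof}
Additivity holds because $L$ is monoidal. Let $f \co X \to X'$ and $g \co X' \to X$ be local maps, and write $gf$ in a basis $\{x, y_l, z_l\}$ as above. As in the proof of Lemma~\ref{lem:negligible}, its diagonal entries at $y_l$ and $z_l$ agree. Its diagonal entry at $x$ is $1$, since $gf$ is an isomorphism on $U^{-1}H_*$. Hence $\tr L(gf) = \tr(gf) = 1$. In particular, $L(f)$ is a nonzero degree-zero map between the lines $L(X)$ and $L(X')$, so they have the same degree.
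\end{proof}

All of our computations use the following observation.

\begin{lemma}\label{lem:compute}
Let $F$ and $L$ be numerical graded fiber functors on $\cC_{i,j}$ and $\cC_{i',\infty}$, respectively, with $i \leq i'$ and $L \leq F \leq \Hhat$. Let $X$ be an object of $\cC_{i',\infty}$ with one tower. Suppose that its image in $\cC_{i,j}$ is the direct sum of a negligible object and a complex $\langle t \rangle$ with a single generator $t$. Then $\deg L(X) = \gr(t)$.
\end{lemma}

\begin{proof}
Since $F$ kills the negligible summand, for every $d$ we have
\[
\dim L(X)_d \leq \dim F(X)_d = \dim F(\langle t \rangle)_d \leq \dim \Hhat(\langle t \rangle)_d.
\]
The right-hand side vanishes unless $d = \gr(t)$.
\end{proof}

\subsection{Higher pivotal homomorphisms}
Applying Theorem~\ref{thm:numerical} inductively, choose numerical graded fiber functors $F_n$ on $\cC_{n,n}$ such that
\[
\Hhat \geq F_1 \geq F_2 \geq F_3 \geq \cdots.
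\]
For each $n$, apply the theorem once more to obtain a numerical graded fiber functor $L_n$ on $\cC_{n,\infty}$ with $L_n \leq F_n$. We fix these choices.

\begin{definition}
For $n \geq 1$, let $P_n \co \mfI \to \Z$ be the homomorphism $P_n(X) = \deg L_n(X)$. For $n \geq 2$, let $\psi_n = P_{n-1} - P_n$.
\end{definition}

\begin{remark}
In $\cC_{1,1}$, a standard complex in the sense of \cite{DHST} is the sum of its final generator and a negligible object. So on classes with $d$-invariant zero, $P_1$ agrees with the pivotal homomorphism of \cite[Section 7]{DHST}, which was the model for our construction.
\end{remark}

\begin{theorem}\label{thm:psi}
The homomorphisms $\psi_n \co \mfI \to \Z$ have the following properties.
\begin{enumerate}
\item For each $X \in \mfI$, only finitely many $\psi_n(X)$ are nonzero.
\item Every $\psi_n$ vanishes on $h(\ThAR)$, and hence on $h(\ThSF)$.
\item For $m, n \geq 2$, we have $\psi_n(Z_m) = \delta_{mn}$.
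\end{enumerate}
\end{theorem}

\begin{proof}
(1) Choose a representative of $X$ and an $m$ such that $U^m$ annihilates the torsion in its homology. For $n > m$, we have $L_n \leq F_{m+1}$. Both $L_n(X)$ and $F_{m+1}(X)$ are lines by Lemma~\ref{lem:line}, so they have the same degree. Thus $P_n(X)$ is independent of $n$ for $n > m$.

(2) If $X$ has a single generator in degree $d$, then $P_n(X) = d$ for all $n$. Hence $\psi_n$ is unaffected by grading shifts. In $\cC_{1,1}$, we have $X_i = \langle y \rangle \oplus \langle x, z \rangle$, and the second summand is negligible by Lemma~\ref{lem:negligible}(2). Lemma~\ref{lem:compute}, applied to $L_n \leq F_1$, gives $P_n(X_i) = 1-2i$ for all $n$. So $\psi_n(X_i) = 0$, and the claim follows from Example~\ref{ex:Xi}.

(3) Suppose first that $m \leq n$. The differential of $Z_m$ vanishes modulo $U^m$, so in $\cC_{m,m}$ we have
\[
Z_m = \langle y \rangle \oplus \langle x, z \rangle, \qquad \omega x = U^{m-1} z.
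\]
The second summand is negligible by Lemma~\ref{lem:negligible}(2). Lemma~\ref{lem:compute}, applied to $L_n \leq F_m$, gives $P_n(Z_m) = \gr(y) = -1$.

Suppose instead that $m > n$. Then $\omega$ vanishes modulo $U^n$, so in $\cC_{n,\infty}$ we have
\[
Z_m = \langle x \rangle \oplus \langle y, z \rangle, \qquad \partial y = U^m z.
\]
The second summand is negligible by Lemma~\ref{lem:negligible}(1). Lemma~\ref{lem:compute}, with $F = L = L_n$, gives $P_n(Z_m) = \gr(x) = 0$. Thus $P_{n-1}(Z_m) - P_n(Z_m)$ equals one if $m = n$ and zero otherwise.
\end{proof}

\section{Examples and Further Questions}\label{sec:7}

\subsection{The manifolds $Y_n$}
We regard the knot Floer complex $\mathit{CFK}(K)$ as a bigraded complex over $\F[\cU, \cV]$, where $\cU$ and $\cV$ have bidegrees $(-2,0)$ and $(0,-2)$. The involution $\iota_K$ of \cite{HM} exchanges the two gradings and the two variables. Let $A_0(K)$ be the subcomplex on which the two gradings agree. It is a complex over $\F[U]$, with $U = \cU\cV$. Let $\Phi$ and $\Psi$ be the maps obtained by differentiating the matrix of $\partial$ with respect to $\cU$ and $\cV$, respectively.

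For odd $n \geq 1$, let $E_n$ be the following complex with involution:
\[
\begin{array}{c|c|c|c}
 & \partial & \iota_K & \text{bidegree} \\ \hline
a & 0 & a + (\cU\cV)^{n-1} e & (0,0) \\
b & \cU^n c + \cV^n d & b + a & (0,0) \\
c & \cV^n e & d & (2n-1,-1) \\
d & \cU^n e & c & (-1,2n-1) \\
e & 0 & e & (2n-2,2n-2)
\end{array}
\]
We use four known results.
\begin{enumerate}
\item[(A)] The class $h(S^3_{+1}(K))$ is represented by $(A_0(K), \iota_K)$. It depends only on the local equivalence class of $(\mathit{CFK}(K), \iota_K)$ \cite[Theorem 1.6]{HHSZsurgery}.
\item[(B)] The complex of $K \# K'$ is the tensor product of those of $K$ and $K'$, with involution $(\id + \Phi \otimes \Psi)(\iota_K \otimes \iota_{K'})$. This product respects local equivalence \cite[Theorem 1.1 and Proposition 2.6]{Zemke}.
\item[(C)] The complex of $4_1$ is $E_1$ \cite[Section 8.2]{HM}.
\item[(D)] For odd $n \geq 3$, the complex of $J_n$ is locally equivalent to $E_n$ \cite[Section 3.2]{HHSZquotient}. Our notation follows \cite[Section 2]{HKPS}, where the case $n = 3$ is tabulated.
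\end{enumerate}

\begin{lemma}\label{lem:Jn}
For odd $n \geq 3$, we have $h(S^3_{+1}(J_n)) = Z_n$.
\end{lemma}

\begin{proof}
The complex $A_0(E_n)$ has basis $a$, $b$, $c' = \cU^n c$, $d' = \cV^n d$, and $e$, with
\[
\partial b = c' + d' \qquad \text{and} \qquad \partial c' = \partial d' = U^n e.
\]
Define $f \co Z_n \to A_0(E_n)$ by $f(x) = a$, $f(y) = c'$, and $f(z) = e$. Its image has the contractible complement $\langle b, c' + d' \rangle$, so $f$ is a homotopy equivalence. The map $\iota_K f + f \iota$ vanishes on $x$ and $z$, and sends $y$ to $\partial b$. It is therefore null-homotopic, by the homotopy which sends $y$ to $b$ and kills $x$ and $z$. Now apply (A) and (D).
\end{proof}

\begin{lemma}\label{lem:Jn41}
For odd $n \geq 3$, we have $h(S^3_{+1}(J_n \# 4_1)) = 0$.
\end{lemma}

\begin{proof}
By (A)--(D), it suffices to find local maps in both directions between $\F[U]$ and $A = A_0(E_n \otimes E_1)$. We write tensor products of generators by juxtaposition, and denote the involution on $A$ by $\iota$. Consider the element
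\[
\zeta = aa + be + U^{n-1} eb + \cU^{n-1} cd + \cV^{n-1} dc
\]
of bidegree $(0,0)$. We have
\begin{align*}
\partial \zeta = {} & (\cU^n ce + \cV^n de) + U^{n-1}(\cU ec + \cV ed) \\
& + \cU^{n-1}(\cV^n ed + \cU ce) + \cV^{n-1}(\cU^n ec + \cV de) = 0.
\end{align*}
Moreover,
\begin{align*}
(\iota_K \otimes \iota_K)\zeta &= (a + U^{n-1}e)(a + e) + (b + a)e + U^{n-1}e(b + a) + \cV^{n-1} dc + \cU^{n-1} cd \\
&= \zeta + U^{n-1} ee.
\end{align*}
The map $\Phi \otimes \Psi$ kills every summand of $\zeta + U^{n-1}ee$ except $\cV^{n-1} dc$. Since $n$ is odd, it sends that summand to $U^{n-1} ee$. Hence $\iota \zeta = \zeta$.

Let $B_n \subset E_n$ be the subcomplex spanned by $b$, $c$, $d$, and $e$. As a complex, $A = \langle aa \rangle \oplus N$, where
\[
N \cong A_0\big(B_n \oplus B_1 \oplus (B_n \otimes B_1)\big).
\]
The complex $B_n$ is the Koszul resolution of $\F[\cU,\cV]/(\cU^n,\cV^n)$, with homology generated by $e$. In particular, $H_*(B_n \otimes B_1) \cong B_n/(\cU,\cV)$ has basis $b, c, d, e$, and of these only $b$ and $e$ contribute to $A_0$. It follows that $H_*(N)$ is torsion and is supported in even degrees.

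Since $H_*(N)$ is torsion and $\zeta$ contains $aa$, the assignment $1 \mapsto \zeta$ is a local map $\F[U] \to A$.

In the other direction, let $\pi \co A \to \F[U]$ take the coefficient of $aa$. This chain map is an isomorphism on $U^{-1}H_*$, and $\pi \iota + \pi$ vanishes on $aa$. The complex $N$ is homotopy equivalent to a sum of complexes $\partial y_l = U^{\eta_l} z_l$ with $y_l$ in odd degree. A chain map from such a sum to $\F[U]$ kills each $y_l$ for degree reasons, and then kills each $z_l$ because $\F[U]$ is torsion-free. So every chain map $N \to \F[U]$ is null-homotopic. Hence $\pi \iota \simeq \pi$, and $\pi$ is a local map.
\end{proof}

\begin{theorem}\label{thm:Yn}
For odd $n \geq 3$, the manifold $Y_n$ bounds a smooth rational homology ball, and $h(Y_n) = Z_n$.
\end{theorem}

\begin{proof}
The second claim follows from Lemmas~\ref{lem:Jn} and \ref{lem:Jn41}.

For the first, recall that $4_1$ bounds a smooth disk in a rational homology ball. This was observed by Cochran using \cite{FS84}; see also \cite{Kawauchi} and \cite[Section 3]{AL}. Consequently, $J_n$ and $J_n \# 4_1$ cobound an annulus in a rational homology $S^3 \times I$. The exterior of the annulus has the rational homology of a circle, generated by a meridian. The Seifert longitudes at the two ends are both null-homologous in the exterior, so they determine the same framing of the annulus. Performing $+1$-surgery along the annulus gives a rational homology cobordism from $S^3_{+1}(J_n)$ to $S^3_{+1}(J_n \# 4_1)$. Removing a neighborhood of an arc joining its two boundary components gives the desired ball.
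\end{proof}

\subsection{The Hendricks--Hom--Stoffregen--Zemke subgroup}
The $\Z^\infty$-subgroup of $\ThZ/\ThSF$ found in \cite{HHSZquotient} is spanned by the manifolds $M_n = S^3_{+1}(T_{2,3} \# J_n)$, for odd $n \geq 3$. According to \cite[Section 3]{HHSZquotient}, we have $\hhat(M_n) = C(n-1)$. Here $C(m)$ is the standard complex with parameters $(+,-1,+,-m)$. It has generators $T_0, \ldots, T_4$ in degrees $0, 0, 1, 1, 2m$, with
\[
\omega T_1 = T_0, \qquad \partial T_1 = U T_2, \qquad \omega T_3 = T_2, \qquad \partial T_3 = U^m T_4.
\]
The definition of $\phi_i$ in \cite{DHST} gives $\phi_i(C(m)) = -\delta_{im}$ for $i \geq 2$.

\begin{theorem}\label{thm:HHSZ}
The $M_n$ form a basis of a direct summand of $\ThZ/\ThSF$. Moreover, the $M_n$, the $Y_n$, and the Brieskorn spheres $\Sigma(2i+1,4i+1,4i+3)$ together form a basis of a direct summand of $\ThZ$.
\end{theorem}

\begin{proof}
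Fix $j \geq 2$. By Theorem~\ref{thm:numerical}, there are numerical graded fiber functors $F$, $F'$, and $L$ on $\cC_{0,j}$, $\cC_{1,j}$, and $\cC_{1,\infty}$, respectively, with $\Hhat \geq F \geq F' \geq L$. Let $Q_j = \deg L \co \mfIhat \to \Z$. We compute it using Lemmas~\ref{lem:negligible} and \ref{lem:compute}.

If $U^{j-1}$ annihilates the torsion in the homology of $X$, then in $\cC_{0,j}$ the complex $X$ is the sum of its tower generator and a negligible object. In this case $Q_j(X) = 0$. If $i \geq j$, then in $\cC_{1,j}$ the complex $X_i$ is the sum of $\langle y \rangle$ and a negligible object, so $Q_j(X_i) = 1-2i$. Similarly, if $m \geq j$, then in $\cC_{1,j}$ the complex $C(m)$ is the sum of $\langle T_4 \rangle$ and the negligible object $\langle T_0, \ldots, T_3 \rangle$, so $Q_j(C(m)) = 2m$.

It follows that the homomorphism
\[
\theta_j = Q_j + \sum_{i \geq j} (2i-1)\phi_i
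\]
vanishes on every $X_i$. Its value on $C(m)$ is one if $m \geq j$ and zero otherwise. On any fixed class, it vanishes for large $j$. Thus the maps $(\theta_{n-1} - \theta_n) \circ \hhat$, for odd $n \geq 3$, define a homomorphism $\vec{\theta} \co \ThZ \to \Z^\infty$ which kills $\ThSF$ and sends the $M_n$ to the standard basis. This proves the first claim.

For the second, let $\vec{\phi} = (\phi_i \circ \hhat)_{i \geq 1}$, and consider
\[
(\vec{\phi}, \vec{\psi}, \vec{\theta}) \co \ThZ \to \Z^\infty \oplus \Z^\infty \oplus \Z^\infty.
\]
This sends the Brieskorn spheres to a basis of the first factor and the $Y_n$ to a basis of the second. The images of the $M_n$ project to a basis of the third. Hence the three families together map to a basis of the target.
\end{proof}

\subsection{Closing remarks}
Our construction of the $P_n$ involves choices, including ultrafilters. Lemma~\ref{lem:compute} determines their values on all the complexes used here. We do not know whether the $P_n$ with $n \geq 2$ are independent of these choices, and we have no algorithm for computing them in general. An explicit formula would be of interest.

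A spin rational homology cobordism induces a local equivalence \cite{HMZ}, so no nontrivial combination of the $Y_n$ bounds a spin rational homology ball. Our methods give no information about those elements of $\cK$ which do bound such a ball.

\end{document}
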